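\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[colorlinks=true, linkcolor=purple, citecolor=purple]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}{Claim}[subsection]
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}

\title{\textbf{An exponential gap in the directed Moore bound for degree two and a nearly matching construction}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n_{d,k}$ be the largest order of a digraph with maximum out-degree at most $d$ and diameter at most $k$, and let $M_{d,k}=1+d+\cdots+d^k$ be the Moore bound. For $d=2$ and large $k$, the \emph{defect} $M_{2,k}-n_{2,k}$ was known only to lie between $3$ and $7\cdot 2^{k-4}$. We determine it up to a power of $\log k$:
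\[ \frac{2^{k+1}}{16k+35}-1< M_{2,k}-n_{2,k}\le C\,\frac{2^k(\log k)^4}{k}.\]
The first inequality comes from a parity argument, which also shows that $k$-geodetic digraphs of minimum out-degree two have excess $\Omega(2^k/k)$. The second comes from a construction that works for every fixed out-degree.
\end{abstract}

\section{Introduction}

\subsection{Motivation and background}

Write $n_{d,k}$ for the maximum order of a digraph in which all out-degrees are at most $d$ and all distances are at most $k$. Counting the walks that leave one vertex gives the \emph{Moore bound}
\[ n_{d,k}\le M_{d,k}:=1+d+\cdots+d^k .\]
The amount by which the order of such a digraph falls short of $M_{d,k}$ is its \emph{defect}. The directed degree-diameter problem, surveyed in \cite{MS13}, can be put as follows.

\begin{problem}\label{prob:main}
How large is the least possible defect $M_{d,k}-n_{d,k}$?
\end{problem}

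Lower bounds on the defect have advanced one unit at a time. Defect zero is impossible for $d,k\ge 2$ \cite{PZ,BT}. Kaur and Kumar \cite{KK} recently proved Gimbert's cyclotomic conjecture, which by \cite{CGGMM} excludes defect one for all $d\ge2$ and $k\ge3$. Slightly more is known in degree two. There Miller and Fri\v{s} \cite{MF} had excluded defect one, and Miller and \v{S}ir\'a\v{n} \cite{MS01} defect two, for $k\ge3$.

The known constructions are far from these bounds. The Kautz digraphs \cite{Kautz} have $d^k+d^{k-1}$ vertices, a proportion of the Moore bound that tends to $1-d^{-2}$. For $d=2$, the iterated line digraphs of the Alegre digraph have $25\cdot2^{k-4}$ vertices (see \cite{FYA,MS13}). As far as we know, the best published estimate in degree two is therefore
\begin{equation}\label{eq:old}
 3\le M_{2,k}-n_{2,k}\le 7\cdot 2^{k-4}-1\qquad(k\ge4).
\end{equation}

\subsection{Related problems}

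A digraph is \emph{$k$-geodetic} if every ordered pair of vertices is joined by at most one walk of length at most $k$. If its minimum out-degree is $d$, then its order is $M_{d,k}+e$ for some $e\ge0$, called the \emph{excess}. Filipovski, Messegu\'e, Miret and Tuite \cite{FMMT} ruled out $e=1$ for $d,k\ge2$. For $d=2$ and $k\ge3$, Tuite \cite{Tuite} ruled out $e=2$, and also $e=3$ for diregular digraphs.

For undirected graphs, Bermond and Bollob\'as \cite{BB} asked whether the least defect is unbounded. Garbe \cite{Garbe} recently showed by an eigenvalue argument that it is at least a small power of the degree when the diameter is $3$ or $5$. Cames van Batenburg and Korsky \cite{CK} showed that it is of smaller order than the Moore bound for every fixed diameter. In both papers the degree grows. Here the degree is fixed and the diameter grows.

\subsection{Our contribution}

We answer Problem \ref{prob:main} in degree two, up to a power of $\log k$.

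\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $k\ge2$,
\[ \frac{2^{k+1}}{16k+35}-1< M_{2,k}-n_{2,k}\le C\,\frac{2^k(\log k)^4}{k}.\]
\end{theorem}

So the defect is $2^k k^{-1+o(1)}$, and neither end of \eqref{eq:old} has the right order. The left-hand inequality improves on \cite{MS01} for every $k\ge9$; at $k=20$ it gives $5907$ in place of $3$. It is part $(i)$ of the next theorem.

\begin{theorem}\label{thm:parity} Let $k\ge2$.
\begin{enumerate}[$(i)$]
\item A digraph with maximum out-degree at most $2$ and diameter at most $k$ has fewer than $\left(1-\frac1{16k+35}\right)2^{k+1}$ vertices.
\item A $k$-geodetic digraph with minimum out-degree at least $2$ has more than $\left(1+\frac1{6k+15}\right)2^{k+1}-2$ vertices.
\end{enumerate}
\end{theorem}

The right-hand inequality in Theorem \ref{thm:main} is the case $d=2$ of the following.

\begin{theorem}\label{thm:construction}
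For every $d\ge2$ there is a constant $C_d$ such that, for all $k\ge2$,
\[ n_{d,k}\ge\left(1-C_d\frac{(\log k)^4}{k}\right)M_{d,k}.\]
\end{theorem}

The proof of Theorem \ref{thm:parity} uses no eigenvalues and no assumption on in-degrees. Like \cite{MS01,Tuite}, it compares the out-trees of nearby vertices by means of their repeats or outliers. The new observation is that a digraph of out-degree two with defect $\delta$ becomes bipartite when $7\delta+3$ vertices are deleted. This conflicts with the fact that walks of length exactly $k+1$ reach almost every vertex, unless $\delta$ is large. The argument is specific to degree two, and we do not know whether Theorem \ref{thm:construction} is close to sharp for $d\ge3$.

Theorems \ref{thm:parity} and \ref{thm:construction} are proved in Sections \ref{sec:parity} and \ref{sec:construction}, which are independent of each other.

\section{Proof of the bounds in degree two}\label{sec:parity}

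\subsection{Notational setup}

Put $M:=M_{2,k}=2^{k+1}-1$, and let $G$ be a digraph of order $n$ as in Theorem \ref{thm:parity}. We may assume that every vertex has exactly two out-arcs. In part $(i)$ we add arcs, allowing loops and parallel arcs, and in part $(ii)$ we delete arcs. Label the two arcs leaving $u$ by $0$ and $1$, and denote their heads by $u0$ and $u1$.

Call a walk \emph{short} if its length is at most $k$, and let $w(u,y)$ be the number of short walks from $u$ to $y$. Then $\sum_y w(u,y)=M$. If $y\ne u$ and $w(u,y)=1$, let $b_u(y)\in\{0,1\}$ be the label of the first arc of the short walk from $u$ to $y$.

Let $\pi$ be a stationary distribution of the random walk that follows each out-arc with probability $1/2$. Stationarity gives $\sum_u\pi(u)\cdot\#\{\text{walks of length $i$ from $u$ to $y$}\}=2^i\pi(y)$. Summing over $0\le i\le k$,
\begin{equation}\label{eq:pi}
 M\pi(y)=\sum_u\pi(u)\,w(u,y).
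\end{equation}

We say that $G-X$ is \emph{bipartite} if there is a map $g:V(G)\setminus X\to\mathbb Z/2\mathbb Z$ that takes different values at the two ends of every arc of $G-X$.

\subsection{Deleting few vertices makes $G$ bipartite}

In this subsection $G$ has diameter at most $k$ and $n=M-\delta$. Let
\[R(u):=\{y: w(u,y)\ge2\}\]
be the set of \emph{repeats} of $u$. Since $w(u,y)\ge1$ for all $y$, we have $|R(u)|\le\delta$.

\begin{lemma}\label{lemma:switch}
Let $y\to y'$ be an arc with both ends outside $\{u\}\cup R(u)\cup R(u0)\cup R(u1)$. Then $b_u(y)\ne b_u(y')$ if and only if $\dist(u,y)=k$.
\end{lemma}

\begin{proof}
Suppose that $\dist(u,y)<k$. The short walk from $u$ to $y$, followed by the arc $y\to y'$, is then the unique short walk from $u$ to $y'$. Hence $b_u(y)=b_u(y')$.

Now suppose that $\dist(u,y)=k$ and $b_u(y)=b_u(y')=i$. Then $ui$ has a walk of length $k-1$ to $y$, and so a walk of length exactly $k$ to $y'$. It also has a walk of length at most $k-1$ to $y'$. Thus $y'\in R(ui)$, a contradiction.
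\end{proof}

\begin{lemma}\label{lemma:bipartite}
There is a set $X$ with $|X|\le7\delta+3$ such that $G-X$ is bipartite.
\end{lemma}

\begin{proof}
Fix a vertex $x$. Let $X$ consist of $x$, $x0$, $x1$ and all repeats of $x,x0,x1,x00,x01,x10,x11$.

Let $y\notin X$. There is exactly one short walk from $x$ to $y$, and it has positive length. So exactly one of $\dist(x0,y)$ and $\dist(x1,y)$ is less than $k$, and the other equals $k$. By Lemma \ref{lemma:switch}, exactly one of $b_{x0}$ and $b_{x1}$ changes along any arc $y\to y'$ of $G-X$. Take $g:=b_{x0}+b_{x1} \pmod 2$.
\end{proof}

\subsection{Walks of length $k+1$}

The next lemma applies to both parts of Theorem \ref{thm:parity}.

\begin{lemma}\label{lemma:hitting}
Suppose that $G-X$ is bipartite, and that every vertex has walks of length exactly $k+1$ to all but at most $m$ vertices. Then
\[ 2(k+2)\,\pi(X)\ge\frac{n-2m}{2^{k+1}}.\]
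\end{lemma}

\begin{proof}
Let $H(v)$ be the probability that the random walk of length $k+1$ from $v$ has a vertex in $X$. We claim that for every arc $v\to v'$,
\begin{equation}\label{eq:H}
 H(v)+H(v')\ge\frac{n-2m}{2^{k+1}}.
\end{equation}
The right-hand side is at most $1$, because $n-m\le2^{k+1}$. So we may assume that $v,v'\notin X$, and then $g(v)\ne g(v')$. At least $n-2m$ vertices $y$ are the end of a walk of length $k+1$ from $v$ and also of one from $v'$. If both walks avoided $X$, we would have $g(v)=g(y)+k+1=g(v')$. Hence at least $n-2m$ walks of length $k+1$ that start at $v$ or $v'$ meet $X$. This proves \eqref{eq:H}.

Choose $v$ according to $\pi$, and let $v'$ be the next vertex of the random walk. Then $v'$ also has distribution $\pi$. By the union bound, each of $H(v)$ and $H(v')$ has expectation at most $(k+2)\pi(X)$. Now take expectations in \eqref{eq:H}.
\end{proof}

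\subsection{Final step}

\begin{proof}[Proof of Theorem \ref{thm:parity}]
$(i)$ Let $n=M-\delta$, and take $X$ from Lemma \ref{lemma:bipartite}. For every $u$ we have
\[\sum_{y\in X}w(u,y)\le M-(n-|X|)=|X|+\delta.\]
So \eqref{eq:pi} gives $\pi(X)\le(8\delta+3)/M$.

Let $v$ and $y$ be vertices. Short walks to $y$ from $v0$ and from $v1$ give two different walks from $v$ to $y$ of length at most $k+1$. If $y\notin R(v)$, at most one of them is short. Thus Lemma \ref{lemma:hitting} applies with $m=\delta$, and
\[ 2(k+2)(8\delta+3)\ge\frac{M(M-3\delta)}{M+1}>M-3\delta-1.\]
It follows that $(16k+35)(\delta+1)>2^{k+1}$. Since $n=2^{k+1}-(\delta+1)$, assertion $(i)$ holds.

$(ii)$ Let $n=M+e$, and let $O(u):=\{y:w(u,y)=0\}$ be the set of \emph{outliers} of $u$. Then $|O(u)|=e$. No vertex has a repeat, so the proof of Lemma \ref{lemma:switch} applies to every arc with both ends outside $\{u\}\cup O(u)$. The proof of Lemma \ref{lemma:bipartite} then shows that $G-X$ is bipartite for
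\[X:=\{x,x0,x1\}\cup O(x)\cup O(x0)\cup O(x1).\]
By \eqref{eq:pi}, $\pi(y)\le1/M$ for all $y$, so $\pi(X)\le(3e+3)/M$.

If $y\notin O(v0)\cup O(v1)$, then there are two walks of length at most $k+1$ from $v$ to $y$, and at most one is short. Lemma \ref{lemma:hitting} with $m=2e$ gives
\[2(k+2)(3e+3)\ge \frac{M(M-3e)}{M+1}>M-3e-1.\]
Hence $(6k+15)(e+1)>2^{k+1}$. Since $n=2^{k+1}-2+(e+1)$, assertion $(ii)$ holds.
\end{proof}

\section{Proof of the construction}\label{sec:construction}

A vertex of the de Bruijn digraph records the last $k$ letters of a stream, and walks of length exactly $k$ already reach every vertex. To gain the missing factor $d/(d-1)$, we must make the walks of lengths $k,k-1,k-2,\dots$ from a vertex end in different places. We keep the recent letters as they are, and replace the oldest block of letters by a colour that achieves this. The colour is computed in a rooted tree. Counters driven by the stream supply the roots, and the recent letters determine where the blocks lie.

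Cutting a stream at the occurrences of a fixed pattern is the marker method of Keane and Smorodinsky \cite{KS} and Krieger \cite{Krieger}. Lemma \ref{lemma:tree} is a nested form of the greedy colouring of subtrees of a tree; cf.\ \cite{Gavril}.

\subsection{Notational setup}

Fix $d\ge2$. Implied constants depend only on $d$, and we may assume that $k$ is large. Put
\[\Sigma:=\{0,\dots,d-1\},\qquad L:=\lceil\log_dk\rceil,\qquad r_j:=d^j.\]
Random words have independent uniform letters in $\Sigma$. We use the following case of Harris's inequality \cite{Harris}: given sets of positions in a random word, the probability that every set contains a non-zero letter is at least the product of the individual probabilities.

For $j\ge2$, a \emph{$j$-signal} is a run of exactly $j$ zeros together with a non-zero letter on each side. Position $i$ is a \emph{$j$-anchor} if a $j$-signal ends at $i$ and the previous $j$-signal ends between $r_j$ and $3r_j$ positions earlier. This depends only on the $4r_j$ letters ending at $i$. Distinct $j$-anchors are at least $r_j$ apart. A word \emph{contains} a $j$-anchor if it contains both signals.

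\begin{lemma}\label{lemma:anchor}
A random word of length $4r_j$ contains a $j$-anchor with probability at least $(4d)^{-4}$.
\end{lemma}

\begin{proof}
Write $r=r_j$, and let $r<i\le2r$ and $r\le i'-i\le2r$. Consider the event that copies of $10^j1$ end at $i$ and $i'$, and that no $j$ consecutive positions outside these copies all hold zeros. By Harris's inequality, its probability is at least $d^{-2j-4}(1-1/r)^{4r}\ge r^{-2}(4d)^{-4}$. On this event the word has exactly two $j$-signals, and $i'$ is an anchor. The events for different pairs $(i,i')$ are disjoint, and there are at least $r^2$ pairs.
\end{proof}

We can therefore fix an integer $W=\Theta(L)$ with $W\ge30L$ such that, for all $j\ge2$,
\begin{equation}\label{eq:W}
\text{a random word of length $Wr_j$ contains a $j$-anchor with probability at least $1-k^{-2}$.}
\end{equation}
Let $T:=\lfloor k/20\rfloor$. Let $K$ be the largest integer with $2Wr_K\le T$, let $J$ be the largest with $2Wr_{J+1}\le r_K$, and let $I$ be the smallest with $r_I\ge L^2$. Then $I<J<K\le L$ and
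\begin{equation}\label{eq:scales}
 r_I=\Theta(L^2),\qquad r_J=\Theta(k/L^2),\qquad r_K=\Theta(k/L).
\end{equation}

\subsection{The counters}

We use a finite automaton with states $h=(z,\theta_I,\dots,\theta_J)$, where $0\le z\le J+1$ and $0\le\theta_j<4r_j$. On reading a letter $c$, it acts as follows.
\begin{itemize}
\item The counter $\theta_j$ is reset to $0$ if $\theta_j=4r_j-1$, or if $c\ne0$, $z=j$ and $\theta_j\ge r_j-1$. Otherwise it increases by $1$.
\item Then $z$ becomes $\min(z+1,J+1)$ if $c=0$, and $0$ otherwise.
\end{itemize}
Thus $z$ counts trailing zeros, and the condition ``$c\neq0$ and $z=j$'' detects the end of a $j$-signal.

A \emph{history} $u$ is a left-infinite sequence of letters, at positions $\dots,-1,0$, together with a state after each letter that obeys these rules. We write $h(u)$ for its last state, $u_{\le e}$ for the history that ends at position $e$, and $uw$ for its extension by a word $w$. Positions are always renumbered so that the last one is $0$. A \emph{$j$-tick} is a position at which $\theta_j=0$. For $I\le j\le J$, we have two facts.
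\begin{enumerate}
\item[(P1)] Consecutive $j$-ticks are between $r_j$ and $4r_j$ positions apart.
\item[(P2)] Every $j$-anchor is a $j$-tick, whatever the state was before its two signals.
\end{enumerate}
The first is immediate. For the second, note that $\theta_j\le r_j-1$ after the first signal. So $r_j-1\le\theta_j\le4r_j-2$ just before the second signal ends, and the counter is then reset.

\begin{lemma}\label{lemma:steer}
Let $h=(z,\theta_I,\dots,\theta_J)$ be a state and $t\ge r_K$. At least $d^{\,t-O(L^2)}$ words of length $t$ end with $1^J0^z$ and take every state to $h$.
\end{lemma}

\begin{proof}
Number the positions $1,\dots,t$ and prescribe the suffix $1^J0^z$. For each $j=I,\dots,J$ in turn, prescribe copies of $10^j1$ ending at $i_j-r_j$ and at $i_j$, where
\[i_j:=t-\theta_j-4a_jr_j,\qquad 1\le a_j\le4J+1.\]
These copies miss the suffix and lie in the last $Wr_j$ positions. There are at most $2J$ earlier copies. Since $4r_j>2(J+2)$, each of them meets a new copy for at most two values of $a_j$. So we can choose the $a_j$ to make all copies disjoint. In total, $O(L^2)$ letters are prescribed.

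Choose the other letters at random. Require, for every $j$, that no $j$ consecutive unprescribed positions among the last $Wr_j$ all hold zeros. By Harris's inequality this has probability at least $\prod_j(1-1/r_j)^{Wr_j}\ge4^{-WJ}=d^{-O(L^2)}$. When it holds, $i_j$ is a $j$-anchor and no $j$-signal ends after it. By (P2), the $j$-th counter is $0$ at $i_j$. It then cycles with period $4r_j$ and finishes at $\theta_j$. The suffix gives the right value of $z$.
\end{proof}

\subsection{Nested colourings of a tree}

Put $S:=1+d+\cdots+d^L$. For $m\ge L$ and a word $v$, define
\[ C_m:=\{1,\dots,S\}\times\Sigma^{m-L},\qquad N_m(v):=\{vw:\ m-L\le|w|\le m,\ |vw|\ge m\}.\]

\begin{lemma}\label{lemma:tree}
There are maps $\chi_m$ $(m\ge L)$, from the words of length at least $m$ to $C_m$, with the following properties.
\begin{enumerate}[$(i)$]
\item For $c\in\Sigma$ and $|y|\ge m$, deleting the last coordinate of $\chi_{m+1}(cy)$ gives $\chi_m(y)$.
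\item The map $\chi_m$ is injective on every $N_m(v)$.
\item If $|v|\ge L$, then $\chi_m$ maps $N_m(v)$ bijectively onto $C_m$, and it takes every value on at least $d-1$ words $vw$ with $|w|=m+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We define $\chi_m$ by induction on $m$. For each $m$ we run through the words $v$ in order of length, and at $v$ we colour the words $vw$ with $|w|=m$. The other words of $N_m(v)$ are coloured by then.

Let $m=L$. If $v$ is empty, no word of $N_L(v)$ has been coloured. Otherwise the coloured ones lie in $N_L(v^-)$, where $v^-$ is $v$ without its last letter, so their colours are distinct. As $|N_L(v)|\le S$, we can give the remaining words distinct unused colours.

To pass from $m$ to $m+1$, we only have to choose the last coordinates. If $v$ is empty, use the first letter of the word. Otherwise write $v=cv'$. Deleting the first letter maps $N_{m+1}(v)$ injectively into $\bigcup_{b\in\Sigma}N_m(v'b)$. So each value of $\chi_m$ is inherited by at most $d$ words of $N_{m+1}(v)$. The words that are already coloured are mapped into $N_m(v')$, so at most one of these $d$ words is already coloured. Hence their last coordinates can be made distinct. This proves $(i)$ and $(ii)$.

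If $|v|\ge L$, then $|N_m(v)|=|C_m|$, which gives the bijection. The sets $N_m(vb)$, $b\in\Sigma$, are disjoint, so every value is taken exactly $d$ times on their union. The words $vw$ in this union with $|w|\le m$ lie in $N_m(v)$, and account for each value at most once. This proves $(iii)$.
\end{proof}

\subsection{Encoding a segment}

A sequence of maps $\psi_a$, from histories to finite sets $P_a$, is \emph{nested} if each $\psi_a$ is obtained from $\psi_{a+1}$ by composing with a map $P_{a+1}\to P_a$. The index $a$ will be the number of letters that a walk is free to choose. A word is \emph{reserved} if it consists of ones followed by zeros, where either part may be empty.

\begin{lemma}\label{lemma:segment}
Let $I\le j\le J$ and $t>2L$. There are nested maps $\psi_0,\dots,\psi_t$ to sets $P_0,\dots,P_t$ such that the following hold.
\begin{enumerate}[$(i)$]
\item The value $\psi_t(u)$ depends only on the letters of $u$ in $(-t-5r_j,0]$ and its $j$-ticks in $(-t-5r_j,-t]$.
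\item For every history $s$, every $a$ with $L+j\le a\le t$ and every $q\in P_a$, there is a word $w$ with $j\le|w|\le a$ and $\psi_a(sw)=q$ whose last $j$ letters do not form a reserved word. If $a=t$, we can take $|w|=t$.
\item There is a number $\kappa_j$, with $1-O(L/r_j)\le\kappa_j\le1$, such that
\[ |P_a|=\begin{cases}1&\text{if }a<L+j,\\ \kappa_j\,d^{a+1}/(d-1)&\text{if }L+j\le a<t,\\ \kappa_j\,d^t&\text{if }a=t.\end{cases}\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $r=r_j$. The \emph{label} of a history is the word formed by its last $j$ letters. Of the $r$ possible labels, $j+1$ are reserved. Declare $4L+4$ others \emph{spare}, and index them by the pairs $(i,\sigma)$ with $1\le i\le2L+2$ and $\sigma\in\{0,1\}$. The remaining labels are \emph{ordinary} and form a set $\Lambda$. Assign distinct integers $f(\lambda)\in[0,r)$ to the ordinary labels.

For a history $u$ and $\lambda\in\Lambda$, let $\ell_\lambda(u)$ be the least $\ell\ge0$ such that $-t-f(\lambda)-\ell$ is a $j$-tick. By (P1), $\ell_\lambda(u)<4r$. Call $\lambda$ \emph{blocked} for $u$ if $\ell_\lambda(u)\le L$. The ticks responsible for blocking lie in an interval of $r+L\le2r$ positions. There are at most two of them, so at most $2L+2$ labels are blocked. List these in order of $f$. Note that if $|w|\le t$, then $\ell_\lambda(sw)$ depends only on $\lambda$, $s$ and $|w|$.

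Fix a surjection $\gamma:\{0,1\}\times\Sigma^L\to\{1,\dots,S\}$, which exists since $S<2d^L$. For $a<L+j$, let $\psi_a$ be constant. For $L+j\le a<t$, put $m:=a-j$ and $P_a:=\Lambda\times C_m$, and define $\psi_a(u)$ as follows.
\begin{itemize}
\item If the label $\lambda$ of $u$ is ordinary, then $\psi_a(u):=(\lambda,\chi_m(y))$, where $y$ consists of the $m+\ell_\lambda(u)$ letters preceding the label.
\item Suppose that the label is the spare label $(i,\sigma)$, and that there is an $i$-th blocked label $\lambda$. Let $c_1,c_2,\dots$ be the letters preceding the label, read backwards. Then
\[\psi_a(u):=\bigl(\lambda,\ (\gamma(\sigma,c_1\cdots c_L),c_{L+1},\dots,c_m)\bigr).\]
\item In all other cases, $\psi_a(u):=(\lambda_0,(1,0,\dots,0))$ for a fixed $\lambda_0\in\Lambda$.
\end{itemize}
These maps are nested by Lemma \ref{lemma:tree}$(i)$.

We verify $(ii)$ for $a<t$. Fix $s$ and $(\lambda,q')\in P_a$, and let $\ell$ be the common value of $\ell_\lambda(sw)$ for $|w|=a$.

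\textbf{Case 1:} $\ell\le L$.

Here $\lambda$ is the $i$-th blocked label for some $i$. A suitable choice of $m$ letters, followed by a spare label $(i,\sigma)$, gives the value $(\lambda,q')$.

\textbf{Case 2:} $\ell>L$.

Let $v$ consist of the last $\ell$ letters of $s$. If $|w'|=m-D$ with $0\le D\le L$, then $\ell_\lambda(sw'\lambda)=\ell-D$, and therefore
\[\psi_a(sw'\lambda)=(\lambda,\chi_m(vw')).\]
The words $vw'$ run through $N_m(v)$, so one of them has colour $q'$ by Lemma \ref{lemma:tree}$(iii)$.

It remains to define $\psi_t$. We claim that, for each $s$, every value $(\lambda,q')$ of $\psi_{t-1}$ is taken on at least $d-1$ histories $sw$ with $|w|=t$ and non-reserved label. Now $m=t-1-j$, and $w$ has $m+1$ letters before its label. Let $\ell:=\ell_\lambda(sw)$. If $\ell\le L$, argue as in Case 1; the first letter of $w$ is free, so there are at least $d$ choices. If $\ell>L$, apply Lemma \ref{lemma:tree}$(iii)$ with $v$ the last $\ell-1$ letters of $s$. This proves the claim.

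For each $s$ and each value of $\psi_{t-1}$, number these words $w$ in lexicographic order. Let $\psi_t(sw)$ be the pair consisting of $\psi_{t-1}(sw)$ and the number of $w$ modulo $d-1$. Use the residue $0$ if the label is reserved. Then $(ii)$ holds for $P_t:=P_{t-1}\times\mathbb Z/(d-1)\mathbb Z$.

All these definitions use only the data listed in $(i)$. Finally, $(iii)$ holds with $\kappa_j:=(|\Lambda|/r)(1-d^{-L-1})$.
\end{proof}

\subsection{Encoding a block}

The code for a segment looks at letters and ticks before that segment. We now join segments of geometrically increasing lengths, so that the code for a typical block depends only on the letters of the block.

\begin{lemma}\label{lemma:block}
Let $r_K\le t\le T$. There are nested maps $\Psi_{t,0},\dots,\Psi_{t,t}$ to sets $Q_{t,0},\dots,Q_{t,t}$ such that the following hold.
\begin{enumerate}[$(i)$]
\item The value $\Psi_{t,t}(u)$ depends only on the last $t$ letters of $u$ and the state before them.
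\item For every history $s$, every $a$ and every $q\in Q_{t,a}$, there is a word $w$ with $|w|\le a$ and $\Psi_{t,a}(sw)=q$.
\item We have $\displaystyle\sum_{a=1}^t d^{-a}|Q_{t,a}|\ge\frac d{d-1}\bigl(t-O(L^3)\bigr)$.
\item Call $y\in\Sigma^t$ \emph{good} if the pair $(\Psi_{t,t}(sy),h(sy))$ does not depend on $s$. A random word is good with probability at least $1-1/k$. For every $q\in Q_{t,t}$ and every state $h$, some good word $y_t(q,h)$ gives the pair $(q,h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Number the last $t$ letters of a history $1,\dots,t$. Put $p_j:=2Wr_j$ for $I\le j\le J$, and $p_{J+1}:=t$. \emph{Segment $j$} is the interval $(p_j,p_{j+1}]$, and its length $t_j$ is at least $2Wr_j$. Let $\psi^j_a$ be the maps of Lemma \ref{lemma:segment} for $j$ and $t_j$, evaluated on the history that ends at $p_{j+1}$. Call $\psi^j_{t_j}$ the \emph{name} of segment $j$.

If $t-a\le p_I$, let $\Psi_{t,a}$ be the list of all names. If $p_j<t-a\le p_{j+1}$, put $a':=p_{j+1}-(t-a)$, and let $\Psi_{t,a}$ be $\psi^j_{a'}$ followed by the names of the later segments. In each case $Q_{t,a}$ is the product of the corresponding sets. These maps are nested, and $(i)$ holds because $p_j\ge5r_j$.

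For $(ii)$, apply Lemma \ref{lemma:segment}$(ii)$ to the entries of $q$ from left to right, using a word of length exactly $t_j$ for the name of segment $j$. If the first entry lies in a one-element set, use the empty word for it. Unless $|Q_{t,a}|=1$, the last $J$ letters of the resulting word are not reserved.

For $(iii)$, suppose that $t-a$ lies in segment $j$ and $a'\ge L+j$. Then
\[ d^{-a}|Q_{t,a}|=\frac d{d-1}\,\kappa_j\cdots\kappa_J\ge\frac d{d-1}\bigl(1-O(L/r_j)\bigr).\]
This covers all but $p_I+O(L^2)=O(L^3)$ values of $a$. For $j<J$ we have $t_j=O(Lr_j)$. So by \eqref{eq:scales}, the error terms add up to
\[\sum_{j=I}^J t_j\,O(L/r_j)=O(JL^2)+O(kL/r_J)=O(L^3).\]

To obtain $(iv)$, we change the maps on a few words. We have $|Q_{t,t}|\le d^{\,t-p_I}$, and $p_I=\Theta(L^3)$. So for each state $h$ we can choose distinct words $y_t(q,h)$, $q\in Q_{t,t}$, among those supplied by Lemma \ref{lemma:steer}. The words for different states are automatically distinct. On histories that end in $y_t(q,h)$, redefine $\Psi_{t,t}$ to be $q$, and change the other $\Psi_{t,a}$ accordingly. These words are now good. Properties $(i)$ and $(iii)$ are unaffected. So is $(ii)$, because the last $J$ letters of $y_t(q,h)$ are reserved.

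Finally, suppose that for each $j$ with $I\le j\le J$, the word $y$ contains a $j$-anchor within its first $Wr_j$ letters. By (P2), $y$ determines $z$ and $\theta_j$ from position $Wr_j$ onwards. Since $p_j-5r_j\ge Wr_j$, it determines all names and the last state. So $y$ is good. By \eqref{eq:W}, the supposition fails with probability at most $Jk^{-2}\le1/k$.
\end{proof}

\subsection{Final step}

\begin{proof}[Proof of Theorem \ref{thm:construction}]
A position $e\le-10T$ of a history is a \emph{cut} if $e+10T$ is a $K$-anchor. Distinct cuts are at least $r_K$ apart. A \emph{frame} is a triple $e_0<e_1<e_2$ of consecutive cuts such that
\[ e_1-e_0\le T,\qquad e_2-e_1\le T,\qquad e_1>-k,\qquad e_0\le-k+2T.\]
Every frame lies in $(-k-T,-k+4T]$. Since $4r_K\le T$,
\begin{equation}\label{eq:frames}
\text{the cuts in $(-k-T,-k+4T]$, and so the frames, depend only on the letters after $-k+8T$.}
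\end{equation}

We attach a record $F(u)$ to each history $u$. If $u$ has no frame, then $F(u)$ consists of the state at position $-k+2T$ and all letters after that position.

Otherwise, take the earliest frame, and put $t:=e_1-e_0$, $t':=e_2-e_1$ and $a:=\min(t,e_1+k)$. Let $y$ be the word in $(e_1,e_2]$ if this word is good, and let
\[y:=y_{t'}\bigl(\Psi_{t',t'}(u_{\le e_2}),\,h(u_{\le e_2})\bigr)\]
if it is not. In both cases $y$ is good, and it determines $\Psi_{t',t'}(u_{\le e_2})$ and $h(u_{\le e_2})$. With $x$ the word in $(e_2,0]$, set
\[ F(u):=\bigl(e_0,\ e_1,\ e_2,\ \Psi_{t,a}(u_{\le e_1}),\ y,\ x\bigr).\]

Let $G$ be the digraph whose vertices are the finitely many records, with an arc from $F(u)$ to $F(uc)$ for every history $u$ and letter $c$. Loops may be discarded.

\begin{claim}
The record $F(uc)$ is determined by $F(u)$ and $c$. Hence all out-degrees of $G$ are at most $d$.
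\end{claim}

\begin{proof}
By \eqref{eq:frames}, $F(u)$ and $c$ determine the frames of $uc$. We describe positions using the numbering of $u$.

\textbf{Case 1:} $u$ has no frame.

We know all states from $-k+2T$ onwards and all later letters. Any frame of $uc$ starts at $-k+2T+1$. By Lemma \ref{lemma:block}$(i)$, we can compute $F(uc)$, whether or not $uc$ has a frame.

\textbf{Case 2:} The earliest frame of $u$ has $e_1>-k+1$.

This is also the earliest frame of $uc$. The word $y$ is unchanged and $a$ does not increase. Since the maps $\Psi_{t,a}$ are nested, $F(uc)$ is determined.

\textbf{Case 3:} The earliest frame of $u$ has $e_1=-k+1$.

From $y$ and $x$ we know $\Psi_{t',t'}(u_{\le e_2})$, all states from $e_2$ onwards, and all letters after $e_2$. The earliest frame of $uc$, if there is one, either starts with $e_1,e_2$ or starts at or after $e_2$. In both cases these data determine $F(uc)$. If $uc$ has no frame, they determine $F(uc)$ because $e_2\le-k+1+2T$.
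\end{proof}

\begin{claim}\label{claim:diameter}
The digraph $G$ has diameter at most $k$.
\end{claim}

\begin{proof}
Given histories $s$ and $u$, we need a word of length at most $k$ that extends $s$ to a history with record $F(u)$.

Suppose that $u$ has no frame. By Lemma \ref{lemma:steer}, a word of length $r_K\le2T$ takes $h(s)$ to the state recorded in $F(u)$. Follow it by the $k-2T$ recorded letters. By \eqref{eq:frames}, the resulting history has no frame, so its record is $F(u)$.

Now let $F(u)=(e_0,e_1,e_2,q,y,x)$. By Lemma \ref{lemma:block}$(ii)$, there is a word $w$ with $|w|\le a\le e_1+k$ and $\Psi_{t,a}(sw)=q$. The word $wyx$ has length $|w|-e_1\le k$. By \eqref{eq:frames}, $swyx$ has the same frames as $u$. Since $y$ is good, $F(swyx)=F(u)$.
\end{proof}

\begin{claim}
The digraph $G$ has at least $\bigl(1-O(L^4/k)\bigr)M_{d,k}$ vertices.
\end{claim}

\begin{proof}
Place independent uniform letters at the positions $\dots,-1,0$. For $r_K\le t\le T$ and $1\le a\le t$, let $E_{t,a}$ be the event that
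\begin{itemize}
\item $e_0:=-k+a-t$ and $e_1:=-k+a$ are consecutive cuts, and
\item the next cut $e_2$ is at most $e_1+T$, and the word in $(e_1,e_2]$ is good.
\end{itemize}
These events are pairwise disjoint, since $e_0\le-k<e_1$. For fixed $t$ they are translates of each other, so they have a common probability $\rho_t$.

By \eqref{eq:frames}, $E_{t,a}$ depends only on the last $k-a$ letters. So it holds for exactly $\rho_td^{k-a}$ choices of these letters. As in the proof of Claim \ref{claim:diameter}, each such choice occurs in a record together with each $q\in Q_{t,a}$. The record determines $t$, $a$, $q$ and the $k-a$ letters. By Lemma \ref{lemma:block}$(iii)$,
\begin{equation}\label{eq:count}
|V(G)|\ge\sum_t\rho_t\sum_{a=1}^td^{k-a}|Q_{t,a}|\ge\frac{d^{k+1}}{d-1}\Bigl(1-O(L^3/r_K)\Bigr)\sum_tt\rho_t .
\end{equation}

The last sum is the probability that some $E_{t,a}$ occurs. Put $T':=\lfloor T/2\rfloor$, so that $T'\ge Wr_K$. By \eqref{eq:W}, with probability at least $1-3k^{-2}$ there is a cut in each of the intervals
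\[(-k-T',-k],\qquad(-k,-k+T'],\qquad(-k+T',-k+2T'].\]
Then the last cut $e_0\le-k$ and the next two cuts $e_1,e_2$ form a frame. Conditionally on the letters after $-k+8T$, the word in $(e_1,e_2]$ is uniform, so it is good with probability at least $1-1/k$. Hence $\sum_tt\rho_t\ge1-2/k$. The claim follows from \eqref{eq:count}, since $r_K=\Theta(k/L)$ and $d^{k+1}/(d-1)>M_{d,k}$.
\end{proof}

The three claims prove Theorem \ref{thm:construction} for large $k$, and the remaining values of $k$ are covered by increasing $C_d$.
\end{proof}

Theorem \ref{thm:main} follows from Theorem \ref{thm:parity}$(i)$ and the case $d=2$ of Theorem \ref{thm:construction}.

\section*{AI statement}

This article, including its proofs, was produced by an AI system. The proofs have not been checked by computer.

\end{document}
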